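\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\rel}{\Omega_{\mathrm{rel}}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\bd}{{\partial\Delta^k}}

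\begin{document}

\title{Exponentiation of dg manifolds of arbitrary amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite-dimensional $\ZZ$-graded dg manifold, with coordinates of both signs allowed, integrates to a finite-dimensional derived Lie $\infty$-groupoid. So does every Banach dg manifold that is Fredholm. As applications, we integrate Batalin--Vilkovisky manifolds to $(-1)$-shifted symplectic derived groupoids, construct exact lattice models of AKSZ theories, and give finite-dimensional presentations of the solution stacks of semilinear elliptic gauge theories whose gauge algebra may be open and reducible.
\end{abstract}

\maketitle

\section*{Introduction}

This paper attaches to every $\ZZ$-graded dg manifold a global, finite-dimensional object of which it is the infinitesimal part.

Liao and Sti\'enon~\cite{LS} showed that the infinite jet of the exponential map makes sense on any $\ZZ$-graded manifold, and that Fedosov's iteration~\cite{Fed} computes it. In the presence of a homological vector field $Q$, such jets describe a dg manifold $\M$ near each zero of $Q$ by an $L_\infty$-algebra, that is, by a formal moduli problem. Coordinates of negative degree encode equations, and coordinates of positive degree encode infinitesimal symmetries. When both occur, as in the Batalin--Vilkovisky (BV) formalism~\cite{BV}, the symmetries need only close up to homotopy on a singular set of solutions. One expects $\M$ to be the infinitesimal form of a derived differentiable stack. The problem is to construct that stack and to show that it is finite-dimensional.

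Sullivan~\cite{Sul} and \v{S}evera~\cite{Sev} proposed a candidate: its $k$-simplices are the dg morphisms $T[1]\Delta^k\to\M$. It has mostly been studied when no coordinate has negative degree. For Lie algebroids, Crainic and Fernandes~\cite{CF} determined when it yields a Lie groupoid, and Tseng and Zhu~\cite{TZ} showed that it always yields a stacky one. For $L_\infty$-algebras we refer to Hinich~\cite{Hin}, Getzler~\cite{Get}, Henriques~\cite{Hen}, and the finite-dimensional integration of Rogers and Wolfson~\cite{RW}. For general nonnegatively graded dg manifolds, \v{S}evera and \v{S}ira\v{n}~\cite{SS} obtained a global infinite-dimensional integration and local finite-dimensional ones. Differentiation is treated in~\cite{LRWZ,CdH}. At the other extreme, when no coordinate has positive degree, Behrend, Liao and Xu~\cite{BLX} constructed finite-dimensional path spaces. In derived geometry, Nuiten~\cite{Nui} identified Lie algebroids with formal moduli problems, proved a version of Lie's second theorem, and integrated $L_\infty$-algebras.

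We treat coordinates of both signs, and infinite-dimensional $\M$. We prove that Sullivan's stack of any finite-dimensional dg manifold is presented by a finite-dimensional derived Lie $\infty$-groupoid, whose germ along the units recovers $\M$ up to homotopy (Theorem~\ref{integration}). The same holds for Banach dg manifolds which are Fredholm in the sense of Definition~\ref{fredholm}.

The method of~\cite{SS} rests on the fact that the dg morphisms $T[1]\Delta^k\to\M$ form a Banach manifold. This fails as soon as $Q$ has a singular zero locus, even for $k=0$. We therefore never pass to the set of solutions. We keep the whole dg manifold $\Map(T[1]\Delta^k,\M)$ and cut it down, one dimension at a time and relative to the boundary, by equations of the form $\sigma=0$, $Q\sigma=0$. The outcome is a finite-dimensional simplicial dg manifold (Theorem~\ref{main}), and the groupoid is its truncation. Gauge fixing goes back to Kuranishi~\cite{Kur} and Getzler~\cite{Get}, and the framework of covers is taken from Pridham~\cite{Pri} and Behrend--Getzler~\cite{BG}. The main point here is a gauge that is transverse along all degenerate simplices, however large. We obtain it from a convergent version of the iteration used in~\cite{LS}.

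There are three applications. First, symplectic dg manifolds of any degree, BV manifolds in particular, integrate to shifted symplectic derived groupoids (Theorem~\ref{symplectic}). Second, the space of fields of an AKSZ theory~\cite{AKSZ} on a triangulated space has an exact finite-dimensional model with one copy of $T\M$ per simplex (Corollary~\ref{lattice}); for $BF$ theory, a perturbative model of this kind is due to Mnev~\cite{Mn}. Third, a semilinear elliptic theory in the sense of Costello and Gwilliam~\cite{CG} has a finite-dimensional global stack of solutions (Theorem~\ref{elliptic}). The closest earlier results here are those of Pardon~\cite{Par} and Steffens~\cite{Ste} on elliptic equations, and of Behrend and Getzler~\cite{BG} on dg Banach algebras. In our setting the symmetries are given only infinitesimally and up to homotopy, and have to be integrated as well.

Three limitations should be noted. The comparison between $\M$ and the germ of the groupoid is a weak equivalence, and we do not claim an isomorphism. If the coordinates have degree at most $n$, the horn maps above dimension $n$ are \'etale, but they cannot always be made invertible, even for Lie algebroids~\cite{AM}. In the elliptic case we fix a Sobolev index and do not study the dependence on it.

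The differential forms that we use on simplices are described in the Appendix.

\subsection*{Notations}

The ground field is $\RR$, and Koszul signs are understood. A graded Banach space has finitely many nonzero components, and $V[1]^i=V^{i+1}$. A coordinate of degree $j$ corresponds to a tangent vector of degree $-j$. Finite-dimensional manifolds are Hausdorff and second countable. The dg manifolds that we construct may have components of different dimensions.

Chain maps and homotopies are bounded. A surjection is \emph{split} if it has a bounded linear section, which need not be a chain map. We often use the following fact: in a morphism between split short exact sequences of complexes, if two components are homotopy equivalences, then so is the third.

The symbols $\Delta^k$, $\bd$ and $\Lambda^k_j$ denote both simplicial sets and polyhedra. For a simplicial object $\N_\bullet$ and a finite simplicial set $\Sigma$, we write $\N^\Sigma=\Hom(\Sigma,\N_\bullet)$. We call $\N_k\to\N^{\bd}$ the \emph{boundary map} and $\N_k\to\N^{\Lambda^k_j}$ the \emph{horn maps}. If the boundary maps are submersions for $k\leqslant m$, attaching one simplex at a time shows that $\N^\Sigma$ exists for $\dim\Sigma\leqslant m$, and that inclusions of such $\Sigma$ induce submersions.

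\section{Dg manifolds and covers}

A \emph{graded domain} is a pair $(U,W)$, where $W$ is a graded Banach space and $U\subset W^0$ is open. A morphism $(U,W)\to(U',W')$ is a formal series $\sum_{r\geqslant0} f_r$. Here $f_r$ is a smooth map from $U$ to the bounded, graded symmetric, $r$-linear maps of degree $0$ from $\bigoplus_{i\neq0}W^i$ to $W'$, and $f_0(U)\subset U'$. Morphisms are composed by Taylor's formula. Graded manifolds are glued from graded domains, and their \emph{points} are those of the manifold glued from the sets $U$. In finite dimension these are the graded manifolds of~\cite{LS}.

The inverse function theorem holds: one inverts $f_0$ and then solves recursively for the other coefficients. Hence a \emph{submersion}, meaning a morphism with split surjective tangent maps, is locally a projection, and its base changes exist. The image of an idempotent morphism $e$ is a submanifold. Indeed, in a chart centered at a fixed point, put $\pp=e'(0)$. The morphism $x\mapsto \pp e(x)+(1-\pp)(x-e(x))$ is tangent to the identity and conjugates $e$ to $\pp$.

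A \emph{dg manifold} is a graded manifold with a vector field $Q$ of degree $1$ such that $[Q,Q]=0$. A point $p$ is \emph{classical} if $Q$ vanishes at $p$. The linearization of $Q$ then makes $T_p\M$ a complex. As is usual in derived geometry, \emph{we identify a dg manifold with its germ along the set of classical points}, and morphisms are germs as well.

\begin{definition}\label{fredholm}
A dg manifold $\M$ is \emph{Fredholm} if
\begin{enumerate}
\item as a graded manifold, it is the image of an idempotent $e$ of a graded domain $(U,W)$ with $W$ separable;
\item at each classical point, its tangent complex is homotopy equivalent to a finite-dimensional complex.
\end{enumerate}
\end{definition}

Every finite-dimensional dg manifold $\M$ of constant graded dimension is Fredholm. Indeed, the underlying graded manifold is that of a graded vector bundle~\cite{KS,Vys}. The base of this bundle is a retract of an open subset of a Euclidean space, and the bundle is a summand of a trivial one. Whenever we say that $\M$ is finite-dimensional, we assume its graded dimension to be constant.

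Let $f:\Z\to\B$ be a submersion of dg manifolds. Its \emph{vertical complex} at a classical point $z$ is the kernel $V_z$ of $T_zf$. We write $\partial$ for the differential.

\begin{definition}
The submersion $f$ is \emph{acyclic} if all its vertical complexes are contractible. It is a \emph{cover} if it is also surjective on classical points. A \emph{slice} of $f$ is a morphism $\Sl\to\Z$ such that $\Sl\to\B$ is a submersion with finite-dimensional fibers, and the induced maps of vertical complexes are homotopy equivalences.
\end{definition}

Covers are stable under composition and base change. A countable disjoint union of slices is a slice.

A \emph{gauge} of a complex $V$ is a bounded map $\mu:V\to\A$ of degree $0$ to a graded Banach space such that
\[ (\mu,\mu\partial):V\to\A\oplus\A[1] \]
is split surjective. This is a chain map onto a contractible complex. Its kernel, which we call the \emph{residue} of $\mu$, is therefore a subcomplex whose inclusion is a homotopy equivalence. Gauges with finite-dimensional residue form an open set, on which the graded dimension of the residue is locally constant.

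\begin{lemma}\label{slice}
Let $f:\Z\to\B$ be a submersion of dg manifolds and let $\sigma$ be a section of degree $0$ of a graded Banach bundle over $\Z$. Suppose that $\sigma$ vanishes at a classical point $z$ and that $d\sigma|_{V_z}$ is a gauge. Then, near $z$, the equations $\sigma=0$, $Q\sigma=0$ define a dg submanifold $\Sl$, and $f|_\Sl$ is a submersion. At each classical point of $\Sl$ near $z$, the vertical part of $d\sigma$ is a gauge whose residue is the vertical complex of $f|_\Sl$.
\end{lemma}

\begin{proof}
Trivialize the bundle, with fiber $\A$. A change of trivialization multiplies $(\sigma,Q\sigma)$ by an invertible triangular matrix, so the equations are intrinsic. At a classical point, the differential of $Q\sigma$ is $\pm d\sigma\circ\partial$. Thus the dg morphism $(f,\sigma,Q\sigma):\Z\to\B\times T[1]\A$ is a submersion near $z$, and $\Sl$ is its base change along $\B\times\{0\}$.
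\end{proof}

\begin{corollary}\label{section}
An acyclic submersion has a local dg section through each classical point. In particular, it is an open map on classical points.
\end{corollary}

\begin{proof}
Let $s$ be a contracting homotopy of $V_z$ with $s^2=0$. The projection $\partial s$ onto the image of $\partial$ is a gauge with zero residue. Extend it to a linear function $\sigma$ in a chart centered at $z$. By Lemma~\ref{slice}, $f|_\Sl$ is an isomorphism near $z$.
\end{proof}

Following~\cite{BLX}, a \emph{derived manifold} is a finite-dimensional dg manifold whose coordinates have degree $\leqslant0$. A submersion of derived manifolds is \emph{smooth} if its vertical complexes have cohomology only in degree $0$. The dimension of that cohomology is the \emph{relative dimension}, and the submersion is \emph{\'etale} if it is $0$. The next definition is the differentiable form of Pridham's derived Artin hypergroupoids~\cite{Pri}.

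\begin{definition}
A \emph{derived Lie $\infty$-groupoid} is a simplicial derived manifold whose boundary maps are submersions and whose horn maps are smooth and surjective on classical points.
\end{definition}

In a finite-dimensional dg manifold $\N$, the coordinates of positive degree generate an ideal stable under $Q$. Setting them to zero gives a derived manifold $\N^{\leqslant0}$, the \emph{truncation} of $\N$. Every morphism from a derived manifold to $\N$ factors through it. Truncation preserves classical points, submersions and their base changes. It replaces each tangent complex by its part in degrees $\geqslant0$.

\section{Mapping spaces}

Fix a Fredholm dg manifold $\M$, with $e$ and $(U,W)$ as in Definition~\ref{fredholm}. For a compact rational polyhedron $P$, the Appendix provides a Banach complex $\Omega(P;W)$ of $W$-valued forms, which we grade by total degree.

An element $x$ of degree $0$ is the sum of a function $x_0:P\to W^0$ and of forms of positive degree, which are nilpotent. The condition $x_0(P)\subset U$ defines a graded domain in $\Omega(P;W)$. A morphism of graded domains acts on such forms by its Taylor expansion at $x_0$. By Proposition~\ref{forms}(2), this action is again a morphism of graded domains. In particular $e$ induces an idempotent, whose image we call $\Map(T[1]P,\M)$. This construction is functorial in $\M$, so it does not depend on $e$, and it is contravariant in $P$ for rational piecewise linear maps.

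The vector fields induced by $Q$ and by $d$ commute, and their difference is the homological vector field of~\cite{AKSZ}. Its classical points are the solutions of $dx=Q(x)$, that is, the dg morphisms $x:T[1]P\to\M$. For such a point, $x_0$ takes classical values, and the tangent complex is
\[ T_x=e'(x)\,\Omega(P;W),\qquad \partial=d-Q'(x), \]
up to an overall sign. Here $Q'$ is the Jacobian of an extension of $Q$ to $(U,W)$. We set
\[ \K_k=\Map(T[1]\Delta^k,\M),\qquad \rel(W)=\Omega(\Delta^k,\bd;W). \]

\begin{lemma}\label{reedy}
For every finite ordered simplicial complex $\Sigma$, we have $\K^\Sigma=\Map(T[1]\Sigma,\M)$. The boundary map $\K_k\to\K^{\bd}$ is a submersion, with vertical complexes $e'(x)\,\rel(W)$.
\end{lemma}

\begin{proof}
The first assertion follows from the gluing property in Proposition~\ref{forms}(3). To split the tangent map of the boundary map, extend forms from $\bd$ to $\Delta^k$ and then apply $e'(x)$.
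\end{proof}

The next proposition says that flat superconnections on a simplex are trivial. For smooth forms and finite rank this is known; see for instance~\cite{Ig}. We need control of the dependence on $x$. The series in the proof is the analogue of the one defining the augmentation $\tau$ in~\cite{LS}.

\begin{proposition}\label{trivial}
Let $x$ be a classical point of $\K_k$, let $p\in\M$ be its initial vertex, and let $\delta$ be the differential of $T_p\M$. There is an invertible element $\Phi_x\in\Omega(\Delta^k;\End W)$ of degree $0$, depending continuously on $x$, which restricts to an isomorphism of complexes
\[ \Phi_x:\big(\Omega(\Delta^k;T_p\M),\,d+\delta\big)\longrightarrow (T_x,\partial). \]
\end{proposition}

\begin{proof}
Put $P=\Delta^k$ and $I=[0,1]$, with coordinate $t$. Pull $x$ back along a fixed rational piecewise linear contraction of $P$ onto its initial vertex. This gives a classical point $y$ of $\Map(T[1](P\times I),\M)$ which restricts to the constant $p$ at $t=0$ and to $x$ at $t=1$.

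The idempotent $e'(y)$ is congruent, modulo forms of positive degree, to the idempotent function $\pp=e'(y_0)$. The two are therefore conjugate by the invertible element $c=e'(y)\pp+(1-e'(y))(1-\pp)$, which equals $1$ at $t=0$. Using $c$, transport $\partial$ to the image of $\pp$, and put
\[ \nabla=\partial\circ\pp+(1-\pp)\circ d\circ(1-\pp). \]
This operator commutes with $\pp$ and satisfies the Leibniz rule. It has the form $d+A$, where $A\in\Omega(P\times I;\End W)$ has degree $1$ and depends continuously on $x$.

Let $\iota$ be the contraction with $\partial/\partial t$ and let $h=\int_0^t\iota$. By Proposition~\ref{forms}(4), $dh+hd=1-\varepsilon$, where $\varepsilon u=\pr^*(u|_{t=0})$. For $\kappa\geqslant1$, consider the equivalent norm
\[ \|u\|_\kappa=\sup e^{-\kappa t}\big(|u|+\kappa^{-1/2}|du|\big). \]
We have $|hu|\leqslant\int_0^t|u|$ and $|dhu|\leqslant|u|+|\varepsilon u|+\int_0^t|du|$. Hence $\|h\|_\kappa\leqslant4\kappa^{-1/2}$. Multiplication by $A$ is bounded uniformly in $\kappa$, so $\|hA\|_\kappa<1$ for large $\kappa$, locally uniformly in $x$. The series
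\[ g=\sum_{m\geqslant0}(-hA)^m1\ \in\ \Omega(P\times I;\End W) \]
thus converges and depends continuously on $x$.

For $v\in\Omega(P;W)$, put $\tau v=g\cdot\pr^*v$. It is the unique solution of $(1+hA)u=\pr^*v$. By the homotopy formula, it is equivalently the unique solution of
\begin{equation}\label{transport}
\iota u=0,\qquad \iota\nabla u=0,\qquad u|_{t=0}=v.
\end{equation}
Since $\pp$ is a $0$-form commuting with $\nabla$, uniqueness gives $\pp\,\tau v=\tau(\pp|_{t=0}\,v)$. If $v$ takes values in $T_p\M$, then $u=\partial\tau v$ satisfies $\iota u=0$, $\nabla u=0$ and $u|_{t=0}=(d+\delta)v$. Hence $\partial\tau v=\tau(d+\delta)v$.

It remains to invert $g$. Write $g_r$ and $A_r$ for the components of form degree $r$. As $\iota g_1=0$, the $0$-form part of $\iota\nabla g=0$ reads $\partial g_0/\partial t=-(\iota A_1)g_0$. On almost every segment $\{a\}\times I$, this is a linear differential equation with uniformly bounded coefficients and initial value $1$. So $g_0$ is invertible there, with uniformly bounded inverse, and by continuity it is invertible everywhere. By Proposition~\ref{forms}(2), $g_0^{-1}$ belongs to $\Omega^0(P\times I;\End W)$. Since $g-g_0$ is nilpotent, $g$ is invertible. Take $\Phi_x=(cg)|_{t=1}$.
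\end{proof}

Being a matrix of forms, $\Phi_x$ preserves the condition of vanishing on a subcomplex of $\Delta^k$.

\begin{corollary}\label{bigkan}
The horn maps of $\K_\bullet$ are covers.
\end{corollary}

\begin{proof}
They are submersions by Lemma~\ref{reedy}. Their vertical complexes are isomorphic to $\Omega(\Delta^k,\Lambda^k_j;T_p\M)$, which is contractible by Proposition~\ref{relative}. A rational piecewise linear retraction $\Delta^k\to\Lambda^k_j$ gives a section.
\end{proof}

\section{Integration theorem for dg manifolds}

Given a morphism $\Y_\bullet\to\K_\bullet$ of simplicial dg manifolds, we write
\[ \Z_k=\K_k\times_{\K^{\bd}}\Y^{\bd}. \]
Thus $\Z_k$ consists of the simplices of $\K$ whose boundary is lifted to $\Y$, and $\Z_0=\M$. For $0\leqslant j\leqslant k+1$, regard $\Delta^k$ as the $j$-th face of $\Delta^{k+1}$, so that $\bd\subset\Lambda^{k+1}_j$. Restriction defines
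\[ q_{k,j}:\ \K_{k+1}\times_{\K_k}\Y_k\longrightarrow \K^{\Lambda^{k+1}_j}\times_{\K^{\bd}}\Y^{\bd}. \]
These are the maps by which Behrend and Getzler~\cite{BG} detect weak equivalences.

\begin{theorem}\label{main}
Let $\M$ be a Fredholm dg manifold. There exist a simplicial finite-dimensional dg manifold $\Y_\bullet$ and a simplicial morphism $\Y_\bullet\to\K_\bullet$ with the following properties.
\begin{enumerate}
\item For each $k\geqslant0$, the morphism $\Y_k\to\Z_k$ is a slice of $\Z_k\to\Y^{\bd}$. At a classical simplex with initial vertex $v$, the vertical complex of the boundary map of $\Y$ has the graded dimension of $T_v\Y_0[-k]$.
\item All the maps $q_{k,j}$ are covers.
\item All the horn maps of $\Y_\bullet$ are covers.
\end{enumerate}
If $\M$ is finite-dimensional, one may take $\Y_0=\M$. If the tangent complexes of $\M$ have no cohomology in degrees $<-n$, one may instead require the coordinates of $\Y_0$ to have degree $\leqslant n$.
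\end{theorem}

We postpone the proof to Section~\ref{proof} and first deduce the integration theorem.

\emph{Sullivan's stack} of $\M$ is the sheaf of homotopy types associated with the simplicial presheaf $\mathcal T\mapsto\Hom(\mathcal T,\K_\bullet)$ on derived manifolds, for the topology of open covers. It involves no choices and is functorial in $\M$.

By a \emph{test object} we mean either the germ of a derived manifold at a classical point, or the spectrum of a finite-dimensional local commutative dg algebra in degrees $\leqslant0$ with residue field $\RR$. For a test object $\mathcal T$, let $\N_\bullet(\mathcal T)$ be the simplicial set of morphisms $\mathcal T\to\N_\bullet$. For a classical point $p$ of $\N_0$, let $\N_\bullet(\mathcal T;p)$ consist of those morphisms that send the base point to the totally degenerate simplex at $p$.

The simplicial sets $\K_\bullet(\mathcal T)$, for germs $\mathcal T$, are the stalks of Sullivan's stack. The $\K_\bullet(\mathcal T;p)$ depend only on the germ of $\M$ at $p$. If $\mathcal T$ is the spectrum of an algebra with maximal ideal $\mathfrak m$, then $\K_k(\mathcal T;p)$ is the set of Maurer--Cartan elements of $\mathfrak m\otimes\Omega(\Delta^k;T_p\M)$ for the brackets given by the Taylor coefficients of $Q$ at $p$. This is the nerve~\cite{Hin,Get} of the $L_\infty$-algebra $T_p\M[-1]$, formed with our forms.

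\begin{theorem}\label{integration}
Let $\M$ be a Fredholm dg manifold, and put $\X_\bullet=\Y_\bullet^{\leqslant0}$.
\begin{enumerate}
\item $\X_\bullet$ is a derived Lie $\infty$-groupoid. If the coordinates of $\Y_0$ have degree $\leqslant n$, with $n\geqslant0$, its horn maps in dimensions $k>n$ are \'etale.
\item If $\M$ is finite-dimensional and $\Y_0=\M$, then $\X_0=\M^{\leqslant0}$, and the relative dimension of $\X_k\to\X^{\Lambda^k_j}$ is the number of coordinates of degree $k$ on $\M$.
\item For every test object $\mathcal T$ and every classical point $p$ of $\X_0$, the maps
\[ \X_\bullet(\mathcal T)\to\K_\bullet(\mathcal T)\qquad\text{and}\qquad\X_\bullet(\mathcal T;p)\to\K_\bullet(\mathcal T;p) \]
are weak equivalences of Kan complexes.
\end{enumerate}
Thus $\X_\bullet$ presents Sullivan's stack of $\M$. Its germ at each unit $p$ is weakly equivalent to that defined by $\M$, and its formal moduli problem at $p$ is that of $T_p\M[-1]$.
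\end{theorem}

\begin{proof}
The boundary maps of $\X$ are truncations of submersions. Let $V$ be a vertical complex of a horn map of $\Y$ in dimension $k$. It is acyclic, so the corresponding vertical complex $V^{\geqslant0}$ of $\X$ has cohomology only in degree $0$, of dimension
\[ \dim V^{-1}-\dim V^{-2}+\dim V^{-3}-\cdots. \]
Hence $\X_\bullet$ is a derived Lie $\infty$-groupoid.

The horn map factors as $\Y_k\to\Y^{\bd}\to\Y^{\Lambda^k_j}$, and the second map is a base change of the boundary map of $\Y_{k-1}$. So $V$ has the graded dimension of $T_v\Y_0[-k]\oplus T_{v'}\Y_0[1-k]$ for two vertices $v,v'$. For $k>n$ this vanishes in negative degrees, which proves~(1). If $\Y_0=\M$, the alternating sum telescopes to $\dim(T_v\M)^{-k}$, which proves~(2).

For~(3), note that $\X_\bullet(\mathcal T)=\Y_\bullet(\mathcal T)$. By Corollary~\ref{section}, a morphism from $\mathcal T$ lifts along any cover, and the lift of the base point may be prescribed. The horn maps of $\Y$ and $\K$ are covers, so all four simplicial sets are Kan complexes. Likewise, $q_{k,0}$ is surjective on $\mathcal T$-points, in both versions.

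Let $x$ be a $k$-simplex of $\K_\bullet(\mathcal T)$ with a lift of its boundary to $\Y_\bullet(\mathcal T)$. Apply the surjectivity of $q_{k,0}$ to the $0$-th horn of $s_0x$. We get a simplex of $\Y_\bullet(\mathcal T)$ with the given boundary, whose image is homotopic to $x$ relative to the boundary. A map of Kan complexes with this property for all $k\geqslant0$ is bijective on $\pi_0$ and on all homotopy groups. The same argument applies over $p$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

We construct $\Y_k$ by induction on $k$.

We begin with the candidates for $\Y_0$. At a classical point $p$, the complex $T_p\M$ is the direct sum of its cohomology $H$ and a contractible complex. So it has a gauge with residue $H$. By Lemma~\ref{slice}, $p$ lies on a slice $\Sl$ of $\M\to\mathrm{pt}$ with the graded dimension of $H$. It is defined by a function $\sigma_\Sl$ with values in a graded Banach space $\A_\Sl$. The dg manifold $\Y_0$ will be a countable disjoint union of such slices. If $\M$ is finite-dimensional, we may instead use the single slice $\Sl=\M$, with $\A_\Sl=0$. In either case, at every classical point $v$ of $\Sl$, the map $d_v\sigma_\Sl$ is a gauge of $T_v\M$ with residue $T_v\Sl$.

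Now let $k\geqslant1$, and suppose that $\Y_\bullet\to\K_\bullet$ has been constructed in dimensions $<k$ and satisfies~(1) there. Then $\Y^{\bd}$ is a finite-dimensional dg manifold, and $\Z_k\to\Y^{\bd}$ is a submersion. Both are disjoint unions indexed by the slice $\Sl$ that contains the initial vertex, and we work over one $\Sl$ at a time.

Let $s$ be the homotopy of Proposition~\ref{relative}. The operator $\pi=ds$ projects $\rel(W)$ onto the closed subspace $B(W)=d\,\rel(W)$. Let $z=(x,b)$ be a classical point of $\Z_k$, with $x\in\K_k$, $b\in\Y^{\bd}$, and initial vertex $v\in\Sl$. Its vertical complex is $V_z=e'(x)\rel(W)=\Phi_x\rel(T_v\M)$. Define
\[ \mu_z=\Big(\pi,\ d_v\sigma_\Sl\circ{\textstyle\int_{\Delta^k}}\Big)\circ\Phi_x^{-1}:\ V_z\longrightarrow B(T_v\M)\oplus\A_\Sl[-k]. \]

\begin{lemma}\label{gauge}
The map $\mu_z$ is a gauge, and its residue is isomorphic to $T_v\Sl[-k]$.
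\end{lemma}

\begin{proof}
By Proposition~\ref{relative}, the map $u\mapsto(\beta,\beta',\xi)=(\pi u,du,\int u)$ is an isomorphism
\[ \rel(T_v\M)\longrightarrow B(T_v\M)\oplus B(T_v\M)[1]\oplus T_v\M[-k]. \]
We have $\pi(d+\delta)u=du+\delta\pi u$ and $\int(d+\delta)u=\pm\delta\int u$. In these terms $(\mu_z,\mu_z\partial)$ is
\[ (\beta,\beta',\xi)\longmapsto\big(\beta,\ d_v\sigma_\Sl(\xi);\ \beta'+\delta\beta,\ \pm d_v\sigma_\Sl(\delta\xi)\big). \]
Since $d_v\sigma_\Sl$ is a gauge with residue $T_v\Sl$, this map is split surjective, and its kernel is $\{\beta=\beta'=0,\ \xi\in T_v\Sl[-k]\}$.
\end{proof}

The degeneracies of $\K$ and the simplicial identities define dg morphisms $s_i:\Y_{k-1}\to\Z_k$ for $0\leqslant i<k$.

\begin{lemma}\label{exist}
The submersion $\Z_k\to\Y^{\bd}$ has the following slices, all with the fiber dimension stated in Theorem~\ref{main}(1):
\begin{enumerate}
\item[(a)] a slice through any given classical point;
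\item[(b)] a slice $\Y_k^\circ$ which is a submanifold of $\Z_k$ and through which all the $s_i$ factor.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the simplicial Banach space $\Omega(\Delta^\bullet;W)$. By the Dold--Kan decomposition, $\Omega(\Delta^k;W)$ is the direct sum of $\bigcap_{i>0}\ker d_i$ and the span of the degenerate elements. The projection onto the first summand is a polynomial in faces and degeneracies, so it is bounded. Compose it with a bounded projection onto $\rel(W)$, which exists by Proposition~\ref{forms}(3). The resulting operator is the identity on $\rel(W)$ and kills degenerate elements. Applying it to the component $x$ gives a morphism of graded manifolds $\rho:\Z_k\to\rel(W)$ such that
\begin{equation}\label{rho}
\rho\circ s_i=0\quad\text{for all }i,\qquad d\rho|_{V_z}\text{ is the inclusion of }V_z.
\end{equation}

Put $\A=B(W)\oplus\A_\Sl[-k]$. Let $E$ be the idempotent of the trivial bundle $\Z_k\times\A$ which acts on $B(W)$ through the value of $e'$ at the initial vertex, and on $\A_\Sl[-k]$ as the identity. Its image is a graded Banach bundle, whose fiber at a classical point $z$ is the target of $\mu_z$. Define
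\[ \lambda_z=\mu_z\circ e'(x):\rel(W)\to\A. \]
This operator extends $\mu_z$. By Proposition~\ref{trivial}, it depends continuously on the classical point $z$.

For~(a), use the section $\sigma=E\lambda_z(\rho-\rho(z))$ of the image of $E$. It vanishes at $z$, and $d\sigma|_{V_z}=\mu_z$ by~\eqref{rho}. Lemmas~\ref{slice} and~\ref{gauge} give the slice.

For~(b), let $L\subset\Y^{\bd}$ be the set of boundaries of the simplices $s_iy$, with $y$ classical. For each $i$, the map from $y$ to the boundary of $s_iy$ has the left inverse $d_i$. So it is a closed embedding, and $L$ is closed. Two degenerate simplices with the same boundary are equal. Hence each $b\in L$ is the boundary of a unique degenerate point $z(b)$ of $\Z_k$, and $z(b)$ is continuous in $b$.

By the openness of the gauge condition, there is a positive continuous function $\eta$ on $L$ with the following property. If $\lambda:\rel(W)\to\A$ has degree $0$ and $\|\lambda-\lambda_{z(b)}\|<\eta(b)$, then $E\lambda$ restricts to a gauge of $V_{z(b)}$, whose residue has the same graded dimension as that of $\mu_{z(b)}$. Choose a sufficiently fine locally finite partition of unity $(\chi_a)$ near $L$ on the finite-dimensional graded manifold $\Y^{\bd}$, and points $b_a\in L$. We may arrange that the operator-valued function
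\[ \tilde\lambda=\sum_a\chi_a\,\lambda_{z(b_a)} \]
satisfies $\|\tilde\lambda(b)-\lambda_{z(b)}\|<\eta(b)$ for all $b\in L$.

Now put $\sigma=E\tilde\lambda\rho$. By~\eqref{rho}, $\sigma\circ s_i=0$. Since $s_i$ is a dg morphism, also $(Q\sigma)\circ s_i=0$. As $\rho$ vanishes at $z(b)$, the vertical differential of $\sigma$ there is the restriction of $E\tilde\lambda(b)$, which is a gauge. By Lemma~\ref{slice}, the equations $\sigma=0$, $Q\sigma=0$ define a slice $\Y_k^\circ$ in a neighborhood of $z(L)$. The germs $s_i$ factor through it.
\end{proof}

The next lemma holds for $k=0$ as well. We write $\mathcal G_j$ for the target of $q_{k,j}$, which involves $\Y$ only in dimensions $<k$.

\begin{lemma}\label{open}
For every slice $\mathcal R$ of $\Z_k\to\Y^{\bd}$, the morphism
\[ q^{\mathcal R}_j:\K_{k+1}\times_{\K_k}\mathcal R\to\mathcal G_j \]
is an acyclic submersion.
\end{lemma}

\begin{proof}
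The morphism factors as
\[ \K_{k+1}\times_{\K_k}\mathcal R\longrightarrow\mathcal G_j\times_{\Y^{\bd}}\mathcal R\longrightarrow\mathcal G_j. \]
The first map is a base change of the boundary map of $\K_{k+1}$, and the second is a base change of $\mathcal R\to\Y^{\bd}$. So it is a submersion. Its vertical complex is a split extension of the vertical complex of $\mathcal R\to\Y^{\bd}$ by that of the boundary map of $\K_{k+1}$. Replacing $\mathcal R$ by $\Z_k$ changes this extension by a homotopy equivalence. But $q_j^{\Z_k}$ is a base change of a horn map of $\K$, which is acyclic by Corollary~\ref{bigkan}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $w$ be a classical point of $\mathcal G_j$. By Corollary~\ref{bigkan}, its horn has a classical filler in $\K_{k+1}$. The $j$-th face of the filler is a classical point of $\Z_k$. Choose a slice $\mathcal R$ through this point, by Lemma~\ref{exist}(a) if $k\geqslant1$ and as above if $k=0$. By Lemma~\ref{open} and Corollary~\ref{section}, the image of $q_j^{\mathcal R}$ contains a neighborhood of $w$ in the set of classical points of $\mathcal G_j$. That set is separable and metrizable. So countably many slices suffice to cover it, for all $j$ at once.

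Let $\Y_k$ be the disjoint union of these slices and, if $k\geqslant1$, of $\Y_k^\circ$. Define the faces by $\Y_k\to\Y^{\bd}$, and the degeneracies by $s_i:\Y_{k-1}\to\Y_k^\circ$. The simplicial identities hold in $\Z_k$, and $\Y_k^\circ$ is a submanifold of $\Z_k$, so they hold in $\Y_k$. This completes the induction and proves~(1) and~(2). The assertions on $\Y_0$ follow from the choice of the initial slices.

It remains to prove~(3). By~(1) and induction on the number of nondegenerate simplices,
\begin{equation}\label{etale}
\Y^\Sigma\to\K^\Sigma\ \text{ induces homotopy equivalences of tangent complexes}
\end{equation}
for every finite simplicial set $\Sigma$. Taking $\Sigma=\Delta^k$ and $\Sigma=\Lambda^k_j$, we see that the horn maps of $\Y$ are acyclic submersions, because those of $\K$ are.

Finally, let $w$ be a classical point of $\Y^{\Lambda^{k+1}_j}$. Since $q_{k,j}$ is surjective, there are classical points $x\in\K_{k+1}$ and $y\in\Y_k$ such that $x$ fills the image of $w$ and $d_jx$ is the image of $y$. Thus $(w,y)$ lifts the boundary of $x$ to $\Y$. Apply the surjectivity of $q_{k+1,0}$ to the $0$-th horn of $s_0x$, together with this lift. We obtain a classical point of $\Y_{k+1}$ with boundary $(w,y)$. It fills $w$.
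\end{proof}

\section{Symplectic structures and field theories}

Let $\X_\bullet$ be a derived Lie $\infty$-groupoid and $p$ a classical point of $\X_0$. The tangent complexes at the totally degenerate simplices form a simplicial complex of vector spaces $T_p\X_\bullet$. The \emph{total tangent complex} $\mathbb T_p\X$ is the direct sum totalization $\bigoplus_k N_k(T_p\X_\bullet)[k]$ of its normalization.

An \emph{$m$-shifted symplectic structure} on $\X_\bullet$ is a family of closed $2$-forms $\omega_k$ of degree $m-k$ on $\X_k$ subject to three conditions. First, they vanish under the degeneracies. Second, they form a cocycle:
\begin{equation}\label{cocycle}
L_Q\omega_0=0,\qquad L_Q\omega_k=\pm\sum_{i=0}^k(-1)^id_i^*\omega_{k-1},
\end{equation}
with the signs of the total complex. Third, the pairing that they induce on each $\mathbb T_p\X$ through the Eilenberg--Zilber shuffle map is nondegenerate in cohomology. This is a strict form of the notion introduced in~\cite{PTVV}.

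\begin{theorem}\label{symplectic}
Let $\M$ be a finite-dimensional dg manifold with a $Q$-invariant symplectic form $\omega$ of degree $m\in\ZZ$, and take $\Y_0=\M$. Then $\X_\bullet$ carries an $m$-shifted symplectic structure. For each classical point $p$, there is a quasi-isomorphism $\mathbb T_p\X\to T_p\M$ under which its pairing is the pullback of $\omega_p$. In particular, every BV manifold integrates to a $(-1)$-shifted symplectic derived Lie $\infty$-groupoid.
\end{theorem}

\begin{proof}
Let $\omega_k$ be the pullback to $\X_k$ of the transgression of $\omega$ to $\K_k$~\cite{AKSZ}. The transgression is given on tangent vectors by $(u,u')\mapsto\int_{\Delta^k}\omega_x(u,u')$. It is closed because $\omega$ is. It vanishes under degeneracies because there are no $k$-forms on $\Delta^{k-1}$. The identities~\eqref{cocycle} follow from $L_Q\omega=0$ and Stokes' formula.

Define $\mathbb T_p\Y$ in the same way as $\mathbb T_p\X$. Since $T_p\K_k=\Omega(\Delta^k;T_p\M)$, integration over simplices defines a chain map $J:\mathbb T_p\Y\to T_p\M$, which is the identity on the summand $k=0$. For $k\geqslant1$, the complex $N_k(T_p\Y_\bullet)$ is the vertical complex of a horn map, so it is acyclic. Hence $J$ is a quasi-isomorphism.

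The quotient $\mathbb T_p\Y/\mathbb T_p\X$ is the totalization of finitely many rows $N_\bullet\big((T_p\Y_\bullet)^i\big)$, with $i<0$. All boundary maps of the simplicial vector space $(T_p\Y_\bullet)^i$ are surjective, so each row is exact. Thus $J$ restricts to a quasi-isomorphism on $\mathbb T_p\X$.

The $(a,b)$-shuffles index the top simplices of the standard triangulation of $\Delta^a\times\Delta^b$. So the pairing of $u\in N_a$ with $u'\in N_b$ is, up to the conventional sign,
\[ \int_{\Delta^a\times\Delta^b}\omega_p(\pr_1^*u,\pr_2^*u')=\omega_p(Ju,Ju'). \qedhere \]
\end{proof}

Next we replace the simplex by an arbitrary source. We write $C^\bullet(\Sigma)$ for the simplicial cochains.

\begin{corollary}\label{lattice}
Let $\M$ be finite-dimensional, take $\Y_0=\M$, and let $\Sigma$ be a finite ordered simplicial complex.
\begin{enumerate}
\item $\Y^\Sigma$ is a dg manifold with the graded dimension of $C^\bullet(\Sigma)\otimes T_p\M$. The functor $\Sigma\mapsto\Y^\Sigma$ takes inclusions to submersions and unions to fiber products.
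\item The morphism $\Y^\Sigma\to\Map(T[1]\Sigma,\M)$ induces homotopy equivalences of tangent complexes.
\item $\X^{\Sigma\times\Delta^\bullet}$ is a derived Lie $\infty$-groupoid. On every test object, its map to $\Map(T[1](\Sigma\times\Delta^\bullet),\M)$ is a weak equivalence.
\end{enumerate}
In particular, every solution of the AKSZ equation on $\Sigma$ is gauge equivalent to a classical point of $\Y^\Sigma$.
\end{corollary}

\begin{proof}
Assertion~(1) follows from Theorem~\ref{main}(1), and~(2) is~\eqref{etale}. The inclusion $\Sigma\times\Lambda^k_j\subset\Sigma\times\Delta^k$ is a finite sequence of horn fillings~\cite{BG}. So the horn maps of $\Y^{\Sigma\times\Delta^\bullet}$ are covers, and their truncations are smooth and surjective. The rest follows from Theorem~\ref{integration}(3), since a weak equivalence of Kan complexes induces one on the mapping spaces out of $\Sigma$.
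\end{proof}

Finally, we turn to elliptic theories. Let $F$ be a graded vector bundle of finite rank over a closed manifold $N$. Let $D$ be a first order operator of degree $1$ which makes $\Gamma(F)$ an elliptic complex. Let $l_m:S^mF\to F$, for $2\leqslant m\leqslant r$, be bundle maps of degree $1$ such that
\[ Q(u)=Du+\sum_{m=2}^r\tfrac1{m!}\,l_m(u,\dots,u) \]
is homological. Sections of degree $0$ are the fields, and sections of negative degree are the gauge parameters and their relations. The brackets $l_m$ with $m\geqslant3$ allow for gauge algebras that close only on shell. Flat connections with values in an $L_\infty$-algebra of finite dimension with finitely many nonzero brackets, holomorphic structures on a vector bundle, and anti-self-dual connections are all described in this way.

Fix an integer $\ell>\frac12\dim N$. Let $W=\{u\in H^\ell(F):Du\in H^\ell(F)\}$, with the graph norm.

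\begin{theorem}\label{elliptic}
The pair $(W,Q)$ is a Fredholm dg manifold. Consequently its stack of solutions, that is, its Sullivan stack, is presented by a finite-dimensional derived Lie $\infty$-groupoid. If $F^i=0$ for $i<-n$, with $n\geqslant0$, the horn maps above dimension $n$ may be taken \'etale.
\end{theorem}

\begin{proof}
The space $W$ is a separable graded Hilbert space. Smooth sections are dense in it, since the spectral projections of the Laplacian commute with $D$. The identity $[Q,Q]=0$ expresses $Dl_m(u_1,\dots,u_m)$ as a sum of terms $l_m(\dots,Du_i,\dots)$ and of composites of two brackets. As $H^\ell$ is an algebra, each $l_m$ is bounded on $W$. So $Q$ is a polynomial homological vector field on $W$.

At a classical point, the differential is $\delta=D+A$, where $A$ is a bundle map with coefficients in $H^\ell$. It is bounded on both $H^\ell$ and $W$, and $DA+AD+A^2=0$ on $W$. Hodge theory gives a bounded operator $G:H^\ell\to H^{\ell+1}$ with $DG+GD=1-\Pi$, where $\Pi$ is the harmonic projection. Then
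\[ \delta G+G\delta=1-\Pi+C,\qquad C=AG+GA. \]
The operator $G$ is compact on $H^\ell$, hence so is $C$. The two identities above give
\[ DC=A\Pi-\Pi A+CD+GA^2-A^2G \]
on $W$, and each term on the right is compact from $W$ to $H^\ell$. Therefore $C$ is compact on $W$.

It follows that $\delta G+G\delta$ restricts to a Fredholm operator on $\ker\delta$, with image contained in that of $\delta$. So the image of $\delta$ has finite codimension in $\ker\delta$, and is closed. Closed subspaces of a Hilbert space are complemented. Hence $(W,\delta)$ is the direct sum of its cohomology and a contractible complex. Now apply Theorems~\ref{main} and~\ref{integration}.
\end{proof}

\appendix
\setcounter{section}{1}
\setcounter{theorem}{0}
\section*{Appendix: piecewise polynomial forms}

Let $P$ be a compact rational polyhedron and $W$ a graded Banach space. Following Sullivan~\cite{Sul}, a \emph{piecewise polynomial form} is a family of $W$-valued polynomial forms on the cells of a rational subdivision of $P$, compatible under restriction to faces, and taken up to refinement. Let $\Omega(P;W)$ be the completion of the space of such forms for the norm $\sup|u|+\sup|du|$, where the suprema run over all cells. For a subpolyhedron $P'$, let $\Omega(P,P';W)$ be the kernel of the restriction to $P'$.

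The differential, products, integration over simplices, and pullback by rational piecewise linear maps are bounded. If $P$ is convex, the elements of $\Omega(P;W)$ are bounded measurable forms, determined by their values almost everywhere.

\begin{proposition}\label{forms}
\begin{enumerate}
\item If $W$ is separable, so is $\Omega(P;W)$.
\item Let $f$ be a smooth map from an open subset $U$ of a Banach space $W$ to a Banach space $W'$. Then $u\mapsto f\circ u$ is a smooth map from $\{u\in\Omega^0(P;W):u(P)\subset U\}$ to $\Omega^0(P;W')$.
\item The restriction $\Omega(\Delta^k;W)\to\Omega(\bd;W)$ is split surjective. For a finite simplicial complex $\Sigma$, the space $\Omega(\Sigma;W)$ is the limit of the spaces of forms on its simplices.
\item The operator $h=\int_0^t\iota_{\partial/\partial t}$ is bounded on $\Omega(P\times[0,1];W)$, and $(dh+hd)u=u-\pr^*(u|_{t=0})$.
\end{enumerate}
\end{proposition}

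\begin{proof}
(1) There are countably many rational subdivisions. On each of them, the forms with coefficients of bounded degree make up a finite sum of copies of $W$.

(2) If $u$ is polynomial on each simplex of a triangulation, then $f\circ u$ is, on each simplex, the $C^1$-limit of its Bernstein polynomials. These agree on common faces, so $f\circ u\in\Omega^0(P;W')$. For general $u$, the set $u(P)$ is compact, so each derivative of $f$ is bounded near it. Taylor's formula then shows that composition with $f$ is smooth, with derivative $v\mapsto(f'\circ u)v$.

(3) Choose a rational piecewise linear retraction $r$ of a collar onto $\bd$, and a piecewise linear cutoff $\chi$ supported in the collar and equal to $1$ on $\bd$. Then $u\mapsto\chi\,r^*u$ is a bounded extension operator preserving piecewise polynomial forms. The gluing statement holds for piecewise polynomial forms. It passes to the completions one simplex at a time, because the extension operator splits each fiber product.

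(4) Choose rational triangulations for which $\pr$ is simplicial. Over each simplex of $P$, the cells are stacked between graphs of affine functions. So $h$ preserves piecewise polynomial forms. The homotopy formula is Stokes' formula, in which the contributions of the graphs cancel. It gives the bound on $dhu$.
\end{proof}

\begin{proposition}\label{relative}
The complex $\Omega(\Delta^k,\Lambda^k_j;W)$ is contractible. Let $\nu$ be the constant $k$-form on $\Delta^k$ with integral $1$. On $\Omega(\Delta^k,\bd;W)$ there is a bounded operator $s$ of degree $-1$ such that
\[ ds+sd=1-\nu{\textstyle\int},\qquad s^2=0,\qquad {\textstyle\int}\circ s=0,\qquad s\circ\nu=0. \]
These homotopies commute, in the graded sense, with bounded linear maps of $W$.
\end{proposition}

\begin{proof}
The polyhedra $\Delta^k$ and $\Lambda^k_j$ have rational piecewise linear contractions. By Proposition~\ref{forms}(4), the inclusion of the constants $W$ is a homotopy equivalence for both. So the split surjection $\Omega(\Delta^k;W)\to\Omega(\Lambda^k_j;W)$ has contractible kernel. The sequence
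\[ 0\to\Omega(\Delta^k,\bd;W)\to\Omega(\Delta^k,\Lambda^k_j;W)\to\Omega(\Delta^{k-1},\partial\Delta^{k-1};W)\to0 \]
is split, so its connecting map is a homotopy equivalence. By Stokes' formula it commutes with integration, up to sign. By induction on $k$, the map $\int:\Omega(\Delta^k,\bd;W)\to W[-k]$ is a homotopy equivalence, with section $\nu$.

Choose a contracting homotopy $s'$ of its kernel. Let $s$ be $s'ds'$ on the kernel and $0$ on $\nu W$. All the operators used are built from pullbacks, integrations and products with scalar forms, so they are natural in $W$.
\end{proof}

\end{document}
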